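\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rmk}[tm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\proof}{\noindent{\em Proof.} }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\title{The Chow motive of critical loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a nonsingular projective component of the critical locus of an invariant function on a geometric invariant theory quotient of a nonsingular affine variety. Under an orientation hypothesis, we prove Grothendieck's standard conjectures for $X$. This covers every nonsingular zero locus of the expected dimension of an equivariant section on a projective toric variety or quiver moduli space, with no positivity assumption. When $X$ is the whole critical locus, we construct a Chow--K\"unneth decomposition for which hard Lefschetz holds on Chow motives. In the Calabi--Yau case we show that the Chow motive does not depend on the stability condition. The proofs rest on two facts about the motivic Decomposition Theorem. It holds for maps whose fibres satisfy a K\"unneth formula for Chow groups, and the resulting decomposition by perverse degree passes to critical loci.
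\end{abstract}

\tableofcontents

\section{Introduction}

Corti and Hanamura \cite{ch} conjectured that the Decomposition Theorem \cite{bbd} comes from algebraic cycles: if $f:X\to Y$ is projective and $X$ is nonsingular, the summands of $Rf_*\Q_X$ should be cut out by projectors in the Chow group of $X\times_YX$. De Cataldo and Migliorini \cite{dcm} proved this for semismall maps. There the cycles are combinations of irreducible components, so their homology classes determine them.

At the other extreme stands the map to a point. For this map the conjecture, with hard Lefschetz added, amounts to Murre's conjecture on Chow--K\"unneth decompositions together with a strong form of Grothendieck's Lefschetz standard conjecture. The difficulty is to produce correspondences that separate the degrees of the transcendental cohomology. Semismall maps cannot do this, since their direct images lie in a single perverse degree.

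In this paper we obtain such correspondences from an auxiliary map $f:\X\to Y$ whose fibres are much simpler than $X$. Suppose that $f$ contracts $X$ to a point, and that $X$ is a component of the critical locus of a function pulled back from $Y$. Vanishing cycles then turn the perverse degree on $Y$ into the cohomological degree on $X$. If the perverse projectors of $f$ are algebraic, so are the K\"unneth projectors of $X$, and the same goes for the inverse of the Lefschetz operator. The other components of the critical locus may be arbitrary.

Geometric invariant theory provides many such maps. Let a reductive group $G$ act on a nonsingular irreducible complex affine variety $W$. Let $g$ be an invariant function, $\theta$ a character, and $W^s_\theta\subseteq W^{ss}_\theta$ the stable and semistable loci. For linear $W$ these data form a gauged linear sigma model \cite{witten}.

A {\em Morse--Bott locus} is an open and closed piece of the critical scheme, contained in $g^{-1}(0)$, which is nonsingular of even codimension and has trivial local system of vanishing cycles. It is {\em full} if $g$ has no other critical point on $g^{-1}(0)$. Orbifolds are allowed; see Definition \ref{mb}. We write $h(X)$ for the Chow motive of $X$ and $M\{j\}$ for $M(j)[2j]$.

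\begin{tm}\label{main}
Let $X\subseteq W^s_\theta/G$ be a projective Morse--Bott locus of $g$, of dimension $d$.

{\rm (i)} The Lefschetz standard conjecture holds for $X$. Hence so do all of Grothendieck's standard conjectures.

{\rm (ii)} Assume that $W^{ss}_\theta=W^s_\theta$ and that $X$ is full. Then there is a Chow--K\"unneth decomposition $h(X)=\bigoplus_k h^k(X)$ such that the ample class $\eta$ given by $\theta$ induces isomorphisms of Chow motives
$$\eta^i:\ h^{d-i}(X)\simeq h^{d+i}(X)\{i\}.$$

{\rm (iii)} Assume that the canonical bundle of $[W/G]$ is trivial. Let $(\theta,X)$ and $(\theta',X')$ both be as in {\rm (ii)}, with $X$ and $X'$ nonempty and $G$ acting freely above them. Then $h(X)\simeq h(X')$.
\end{tm}

No finite-dimensionality of motives is assumed. The relative versions are Theorems \ref{crit} and \ref{phases}. In (iii) the varieties need not be birational. When they are $K$-equivalent, (iii) is a case of Wang's conjecture \cite{wang}; when they are derived equivalent, it is a case of Orlov's \cite{orlov}.

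We give the following applications in \S\ref{appl}. The standard conjectures hold for all nonsingular zero loci of equivariant sections on projective quotients of a vector space. They hold in particular for all quasi-smooth complete intersections in simplicial projective toric varieties, and they also hold for simply connected nonsingular projective moduli spaces of quivers with potential. If the bundle is globally generated, or the divisors are nef, we also get the decomposition in (ii).

Several ingredients have precedents. The first step, Theorem \ref{motdec}, is a variant of results of Wildeshaus \cite{wild} and of Cavicchi, D\'eglise and Nagel \cite{cdn} on fibres of abelian or Tate type. Our hypothesis is the K\"unneth property of \cite{totaro, cl}, which is easy to check for quotients. For other recent cases of the conjecture of Corti and Hanamura see \cite{msy, bfim}. Vanishing cycles were used to carry a decomposition from one Hitchin map to another by Maulik and Shen \cite{ms}, and motivically in \cite{hpl, msy}. Hard Lefschetz for the vanishing cohomology of graded potentials is in \cite{dmss}.

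For globally generated homogeneous bundles on flag varieties, one can also reach (i) through the invariant cycle theorem, in the manner of Voisin \cite{voisin}, and we do not claim that case. Cohomological forms of (iii) go back to Chiodo and Ruan \cite{cr}. Motivic forms were known in examples, such as \cite{llw, lat}.

The conjectures above remain open in general, and the method says nothing about a variety with no such presentation. Two smaller points also remain open here. If $X$ is not full, our correspondences are projectors only in cohomology. In the relative case we decompose the motive of a critical locus by perverse degree, but not by supports.

\section{A motivic decomposition theorem for maps with K\"unneth fibres}

Varieties are complex unless stated otherwise, and coefficients are rational. An {\em orbifold} is a variety of pure dimension which is the coarse space of a smooth separated Deligne--Mumford stack.

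\subsection{Relative motives and correspondences}

Let $DM(Y)$ be the category of constructible Beilinson motives on $Y$. We use the following facts.

\smallskip\noindent
(M1) The six operations satisfy base change, the projection formula, localization, homotopy invariance and \'etale descent. If $\pi$ is the quotient map by a finite group $H$, then $\one=(\pi_*\one)^H$. If $Z$ is irreducible, $DM(\C(Z))$ is the colimit of the $DM(U)$ over the dense open sets $U\subseteq Z$, and similarly for algebraic field extensions \cite{cd}.

\smallskip\noindent
(M2) The Betti realization $R:DM(Y)\to D^b_c(Y,\Q)$ commutes with the six operations \cite{ayoub}.

\smallskip\noindent
(M3) Let $a$ be the structure map of a variety $T$ over a field. Then $\Hom(\one\{j\},a^!\one[l])$ is $CH_j(T)$ for $l=0$ and vanishes for $l>0$, compatibly with restriction to open sets \cite{jin}. If $T$ is nonsingular and connected, $\Hom(\one_T,\one_T(j)[l])$ vanishes for $j<0$; for $j=0$ it is $\Q$ if $l=0$ and zero otherwise.

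\smallskip
For an orbifold of dimension $n$ one has $a^!\one\simeq\one\{n\}$. Hence, for proper maps $f:\X\to Y$ and $f':\X'\to Y$ from orbifolds,
\begin{equation}\label{hom}
\Hom(f_*\one,f'_*\one\{j\}[l])=\begin{cases}CH_{\dim\X'-j}(\X\times_Y\X')& l=0,\\ 0& l>0.\end{cases}
\end{equation}
The summands of sums of objects $f_*\one\{j\}$ form the category of relative Chow motives of \cite{ch}; see \cite{jin}.

\begin{defi}{\rm
Let $f:\X\to Y$ be a projective map from an orbifold of dimension $n$, and let $\eta$ be an $f$-ample class. A {\em Lefschetz decomposition} for $f$ is a finite decomposition $f_*\one[n]=\bigoplus_iM^i$ such that $R(M^i)[i]$ is perverse and, for $i\geq0$, the component $M^{-i}\to M^i\{i\}$ of $\eta^i$ is an isomorphism.}
\end{defi}

\subsection{The intersection form at a generic point}

\begin{defi}{\rm
A complete scheme $F$ over an algebraically closed field has the {\em K\"unneth property} if $CH_*(F)\otimes CH_*(T)\to CH_*(F\times T)$ is onto for every variety $T$. A proper map has {\em K\"unneth fibres} if its geometric fibre over every point of the target, closed or not, has this property.}
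\end{defi}

Let $\K(Y)$ be the category of summands of finite sums of objects $f_*\one\{j\}$, where $f$ is a proper map from an orbifold and has K\"unneth fibres.

Let $i:Z\to Y$ be a closed embedding, and let $\iota:i^!M\to i^*M$ be the natural map. For $w:i^*M\to i^!M'$, denote by $c(w)$ the composite $M\to i_*i^*M\to i_*i^!M'\to M'$. Then
$$c(w)c(w')=c(w\iota w'),\qquad i^*c(w)=\iota w .$$
By localization, a morphism has the form $c(w)$ if and only if it vanishes on $Y\setminus Z$. We then say that it is {\em carried} by $Z$.

Let $z$ be a generic point of $Z$, with residue field $K$. Write $M_z$ and $M^z$ for the restrictions of $i^*M$ and $i^!M$ to $z$. An {\em Artin--Tate motive} over $K$ will mean a finite sum of objects $L\{j\}$, where $L$ is a rational representation of the Galois group with finite image. These form a semisimple category with finite-dimensional morphism spaces.

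\begin{lm}\label{key}
Let $M,M'\in\K(Y)$.

{\rm (a)} The restriction $\Hom(i^*M,i^!M')\to\Hom(M_z,M'^z)$ is onto.

{\rm (b)} Every morphism $M_z\to M'^z$ factors through an Artin--Tate motive.

{\rm (c)} Suppose that $Z$ is irreducible and that $RM$ has a summand $IC_Z(L)[k]\neq0$. Then there are an Artin--Tate motive $A\neq0$ and maps $a:A\to M^z$ and $b:M_z\to A$ with $b\iota a=\mathrm{id}_A$.
\end{lm}

\proof
For (a) and (b) we may take $M=f_*\one$ and $M'=f'_*\one\{j\}$. Let $F$ and $F'$ be the fibres over $z$. Then $M_z$ is the cohomological motive of $F$, and $M'^z$ is a twist of the dual of that of $F'$. By (M3), the map in (a) is the restriction from a Chow group of $f^{-1}(Z)\times_Zf'^{-1}(Z)$ to one of $F\times_KF'$. It is onto, as one sees by taking closures.

Over a finite extension $\pi:\Spec K'\to\Spec K$, a given cycle on $F\times F'$ is equivalent to a sum of products of cycles. A product corresponds to a morphism that factors through some $\one\{l\}$. So the pull-back of our morphism factors through a sum $T$ of such objects. Taking the trace, we see that the morphism itself factors through $\pi_*T$. This proves (b).

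For (c), write $M$ as the image of an idempotent $e$ of a sum $M_0$ of objects $f_*\one\{j\}$. Twists only move the gradings, so in the notation we take $M_0=f_*\one$. After a finite extension $K'$ there is a surjection $\tilde F\to F$ with $\tilde F$ nonsingular and projective. Its graph is a cycle on $\tilde F\times F$, which we may assume to be equivalent to a sum of products. Thus the push-forward from the homological motive of $\tilde F$ to that of $F$ factors through a sum of objects $\one\{l\}$. Twisting and dualizing, we get maps
$$a_0:T\to M_0^z,\qquad b_0:M_{0,z}\to T'$$
over $K'$, where $T$ and $T'$ are sums of objects $\one\{l\}$. The push-forward from $\tilde F$ factors through $a_0$, and the pull-back to $\tilde F$ factors through $b_0$.

Spread all this out over a finite \'etale cover of a small open subset of $Z$, and take realizations at a closed point $y$. With $m=\dim\X-\dim Z$, the map $\iota$ becomes the intersection form
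$$\iota_y:H_{2m-k}(F_y)(-m)\longrightarrow H^k(F_y)$$
of \cite{dcm2}. It is a morphism of mixed Hodge structures \cite{saito}. Its source has weights $\geq k$ and its target has weights $\leq k$. By strictness, its image $I$ is pure of weight $k$ and equals the image of the weight $k$ part of the source.

By \cite[8.2.5]{deligne}, that part comes from $H_*(\tilde F_y)$, and the kernel of $H^k(F_y)\to H^k(\tilde F_y)$ is $W_{k-1}$. Hence $\iota_yR(a_0)$ maps onto $I$, and $R(b_0)$ is injective on $I$.

Now $R(e)$ commutes with $\iota_y$, so it preserves $I$. It is nonzero on $I$ for some $k$, because $\iota$ is an isomorphism on the summand $IC_Z(L)$. Therefore $b_0e\iota a_0\neq0$. By adjunction we obtain a nonzero composite $\pi_*T\to M^z\to M_z\to\pi_*T'$ over $K$. By semisimplicity, it maps some simple summand $A$ isomorphically onto a summand of the target.
\qed

For a semismall map, dimension alone forces the cycles on $F\times F$ that occur here to be sums of products. This is the link with \cite{dcm}.

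\subsection{The indecomposable summands}

\begin{lm}\label{alg}
Let $M\in\K(Y)$. Every endomorphism of $M$ satisfies a nonzero polynomial equation over $\Q$. If $RM=0$, then $M=0$.
\end{lm}

\proof
Let $u=c(w)$ be carried by $Z\neq\emptyset$; this always holds with $Z=Y$. We use noetherian induction on $Z$. By Lemma \ref{key}(b), $w_z=ab$ factors through an Artin--Tate motive. Choose $P\neq0$ with $P(b\iota a)=0$. Then $uP(u)=c(wP(\iota w))$, and $wP(\iota w)$ restricts at $z$ to $aP(b\iota a)b=0$. So it vanishes on a neighbourhood of $z$ in $Z$, and $uP(u)$ is carried by a smaller closed set. By induction $uP(u)$ satisfies a polynomial equation, and hence so does $u$.

If $M\neq0$, let $Z$ be the smallest closed set outside which $M$ vanishes. Then $\iota$ is invertible and $M_z\neq0$. Lemma \ref{key}(b), applied to $\iota^{-1}$, shows that $M_z$ is Artin--Tate. So the realization of $M$ is nonzero on an open subset of $Z$.
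\qed

\begin{tm}\label{motdec}
Every object of $\K(Y)$ is a finite sum of indecomposable ones. Each indecomposable object is supported on an irreducible subvariety $Z$. Its realization is a shift of $IC_Z(L)$, with $L$ irreducible of finite monodromy. Two objects of $\K(Y)$ with isomorphic realizations are isomorphic, and a morphism whose realization is invertible is invertible.

In particular, a projective map from an orbifold with K\"unneth fibres satisfies the conjecture of Corti and Hanamura and has a Lefschetz decomposition.
\end{tm}

\proof
By the Decomposition Theorem, $RM$ is a finite sum of shifted simple perverse sheaves. By Lemma \ref{alg}, their number bounds the number of summands of $M$. Let $N$ be indecomposable. The same lemma shows that each endomorphism of $N$ is nilpotent or invertible, so $\End(N)$ is local.

Let $Z$ be the support of a simple summand of $RN$. Take $a$ and $b$ as in Lemma \ref{key}(c), and extend $ab$ to $w:i^*N\to i^!N$ by (a). The stalk of $c(w)$ at $z$ is the nonzero idempotent $\iota ab$. So $c(w)$ is invertible, and $N$ is supported on $Z$. This applies to every simple summand of $RN$, so they all have the same support $Z$.

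Now $\iota$ is invertible. By Lemma \ref{key}, $N_z$ is Artin--Tate and $\End(N)\to\End(N_z)$ is onto. So $\End(N_z)$ is local, and $N_z=L\{j\}$ with $L$ irreducible. The fundamental group of a small open subset of $Z$ surjects onto the finite Galois group through which the action on $L$ factors. Hence $RN=IC_Z(L)[2j-\dim Z]$ with $L$ an irreducible local system.

If $N'$ is indecomposable and $RN'\simeq RN$, then $N'$ has the same $Z$, $L$ and $j$. By Lemma \ref{key}(a), an isomorphism $N_z\simeq N'_z$ and its inverse extend to maps between $N$ and $N'$. The two composites are not nilpotent, so $N\simeq N'$. Thus the realization determines an object up to isomorphism.

Let $v$ be a morphism with $R(v)$ invertible. By the previous step we may assume that $v$ is an endomorphism of some $M$. As $v$ satisfies a polynomial equation, $M$ is the sum of a part where $v$ is invertible and a part where it is nilpotent. The second part has zero realization, so it vanishes.

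Finally, let $M^i$ be the sum of the indecomposable summands of $f_*\one[n]$ of perverse degree $i$. The component $M^{-i}\to M^i\{i\}$ of $\eta^i$ realizes to the isomorphism of the relative hard Lefschetz theorem \cite{bbd}. So it is invertible.
\qed

\section{Quotients by reductive groups}

\subsection{The fibres of a quotient map}

Let a reductive group $G$, not necessarily connected, act on a nonsingular affine variety $W$. Let $\pi:W\to Y=\Spec\C[W]^G$ be the quotient map. Let $\Phi$ be either a point or the variety of complete flags in a representation of $G$.

\begin{pr}\label{git}
Let $U\subseteq W\times\Phi$ be an invariant open set on which $G$ acts properly. Suppose that the orbifold $\X=U/G$ is projective over $Y$. Then $\X\to Y$ has K\"unneth fibres.
\end{pr}

\proof
Extend scalars to the field of a geometric point $y$ of $Y$. By Luna's theorem \cite{luna}, $\pi^{-1}(y)=G\times_H\mathcal N$, where $H$ is reductive and $\mathcal N$ is the null cone of a representation of $H$. Fix a Borel subgroup $B$ of the identity component of $H$. By the Hilbert--Mumford criterion, $\mathcal N$ is the union of the $H$-translates of finitely many $B$-stable linear subspaces $V_\lambda$. So the maps $G\times_BV_\lambda\to\pi^{-1}(y)$ are proper and jointly surjective.

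Let $T$ be a variety with trivial action, and let $F$ be the fibre of $\X$ over $y$. We use equivariant Chow groups \cite{eg}. Proper push-forward, followed by restriction to $U$, gives surjections
$$\bigoplus_\lambda CH^B_*(V_\lambda\times\Phi\times T)\longrightarrow CH^G_*(\pi^{-1}(y)\times\Phi\times T)\longrightarrow CH_*(F\times T).$$
They are compatible with external products. We may replace $B$ by its maximal torus in the groups on the left. The projective bundle formula and homotopy invariance then show that these groups are spanned by external products with cycles on $T$.
\qed

\subsection{Removing strictly semistable points}

\begin{lm}\label{flag}
Let $\theta$ be a character of $G$, and let $\Phi$ be the flag variety of a faithful representation. There is an open set $U$ as in Proposition \ref{git} which contains $W^s_\theta\times\Phi$.
\end{lm}

\proof
Embed $G$ in $GL_N$ so that a maximal torus $T$ of $G$ is diagonal. Let $L_\lambda$ be the ample $GL_N$-linearized line bundle on $\Phi$ with regular dominant weight $\lambda$. Let $U$ be the semistable locus of $\theta^m\boxtimes L_\lambda$. Its quotient is projective over $Y$. For $m\gg0$, the points of $W^s_\theta\times\Phi$ are stable by \cite[Proposition 2.18]{git}. It remains to arrange that all points of $U$ are stable.

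Only finitely many nontrivial subtori $S\subseteq T$ occur as identity components of $T$-stabilizers in $W\times\Phi$. Choose $\lambda$ so that $\sigma(\lambda)|_S\neq0$ for all such $S$ and all permutations $\sigma$. Each component of $\Phi^S$ contains a fixed point of the diagonal torus. So the weight of $S$ on the linearization at a fixed point has the form $(m\theta\pm\sigma(\lambda))|_S$, which is nonzero for $m\gg0$. Hence no point of $U$ is fixed by a nontrivial torus of $G$.

The stabilizer of a closed orbit of $U$ is reductive, so it is finite. It follows that all orbits of $U$ are closed and have finite stabilizers.
\qed

\section{A motivic decomposition theorem for critical loci}

\subsection{The statement}

Let $\X$ be an orbifold, with smooth stack $\fX$, and let $g$ be a regular function on $\X$. Critical points are always taken on $\fX$.

\begin{defi}\label{mb}{\rm
A {\em Morse--Bott locus} of $g$ is the coarse space $X$ of an open and closed substack of the critical scheme of $g$ such that:

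(a) the substack is smooth of pure codimension $2r>0$, and $g$ vanishes on it;

(b) the rank one local system on it given by the reduced cohomology of the Milnor fibres is trivial.

\noindent It is {\em full} if $g$ has no other critical point on $g^{-1}(0)$.}
\end{defi}

\begin{rmk}\label{orient}{\rm
The local system in (b) has monodromy $\pm1$. It is trivial if the substack has no connected \'etale double cover. It is also trivial if the normal bundle has a subbundle of rank $r$ that is isotropic for the Hessian, since the Milnor fibres then retract onto the spheres of that complex bundle. Odd codimension is handled by passing to $g+t^2$ on $\X\times\A^1$.}
\end{rmk}

\begin{tm}\label{crit}
Let $f:\X\to Y$ be a projective map from an orbifold of dimension $n$, with a Lefschetz decomposition for the class $\eta$. Let $g$ be a regular function on $Y$, and let $X$ be a Morse--Bott locus of $g\circ f$, of dimension $d$. Put $M_X=f_*\one_X[d]$.

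{\rm (i)} For each $i\geq0$, there is a cycle in $CH_{d+i}(X\times_YX)$ that induces the inverse of
$$\eta^i:\ \pH^{-i}(RM_X)\longrightarrow\pH^{i}(RM_X).$$

{\rm (ii)} If $X$ is full, then $f|_X$ has a Lefschetz decomposition.
\end{tm}

We prove the theorem by restricting relative correspondences from $\X$ to $X$.

\subsection{Construction of correspondences}

Let $\J$ be the direct image of $\one$ under the inclusion $\Gm\to\A^1$. Cup product with the class of the coordinate of $\Gm$ gives a map $\kappa:\J(-1)[-1]\to\J$. Let $g$ be a function on a variety, and let $i$ and $j$ be the inclusions of $\{g=0\}$ and of its complement. Define
$$\Theta_g(M)=i_*i^!(M\otimes g^*\J).$$
This functor plays the role of the cone of the monodromy logarithm on vanishing cycles. It has the advantage of being a composite of the six operations.

The map $\kappa$ induces a natural transformation $\Theta_g(-1)[-1]\to\Theta_g$, again denoted by $\kappa$. Both $\Theta_g$ and $\kappa$ commute with proper push-forward, smooth pull-back and realization. The functor $\Theta_g$ takes multiplication by a divisor class to multiplication by the same class. Localization on $\A^1$, and on the variety itself, gives triangles
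\begin{equation}\label{t1}
i_*i^!M\longrightarrow\Theta_g(M)\longrightarrow i_*i^*M(-1)[-1]\longrightarrow,
\end{equation}
\begin{equation}\label{t2}
\Theta_g(M)\longrightarrow M\otimes g^*\J\longrightarrow j_*j^*M\longrightarrow.
\end{equation}
If $P$ is a perverse sheaf, then $i^!P$ and $i^*P[-1]$ lie in perverse degrees $0$ and $1$, because $j$ is affine \cite[\S4.1]{bbd}. So (\ref{t1}) gives:
\begin{equation}\label{amp}
\mbox{if $RM$ lies in perverse degree $k$, then $R\Theta_g(M)$ lies in degrees $k$ and $k+1$.}
\end{equation}

\begin{lm}\label{morse}
Let $g$ be a function on an orbifold $\X$. Then $\Theta_g(\one)$ is supported on the critical locus. Let $X$ be a Morse--Bott locus of codimension $2r$, and let $E_X$ be the summand of $\Theta_g(\one)$ supported on $X$. Put $A=\one_X\{-r\}$. There is a map $\alpha:A\to E_X$ such that
$$(\alpha,\kappa\alpha):\ A\oplus A(-1)[-1]\longrightarrow E_X$$
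is an isomorphism.
\end{lm}

\proof
If $g$ is a smooth morphism, then $g^*\J=j_*\one$, and $\Theta_g(\one)=0$ by (\ref{t2}). On a chart $\pi:U\to U/H$ we have $\Theta_g(\one)=(\pi_*\Theta_{g\pi}(\one))^H$. This gives the first assertion.

Next consider $q=\sum_{k=1}^rx_ky_k$ on $\A^{2r}$. Write $H(-)$ for the cohomological motive over $\C$. The object $\Theta_q(\one)$ is supported at the origin, so we may compute it by pushing (\ref{t2}) forward to a point. Both $\A^{2r}$ and $q^{-1}(0)$ are cones. Hence pull-back by $q$ identifies the middle term with $H(\Gm)=\one\oplus\one(-1)[-1]$.

Scaling $x$ identifies $\{q\neq0\}$ with $\Gm\times Q$, where $Q=\{q=1\}$. Since $Q$ is an affine bundle over $\A^r\setminus0$, the third term is
$$H(\Gm)\otimes H(Q)=H(\Gm)\otimes\big(\one\oplus\one(-r)[1-2r]\big).$$
The map from the middle term is the inclusion of the first summand. So $\Theta_q(\one)\simeq H(\Gm)\{-r\}$, and $\kappa$ acts as it does on $H(\Gm)$. This proves the lemma for $q$. It also identifies the degree $2r$ cohomology of $R\Theta_q(\one)$ with the reduced cohomology of the Milnor fibre.

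In general, the Morse lemma shows that $g$ is, \'etale locally along $X$ on a chart $U$, the pull-back of $q$ by a smooth map. By condition (b), the local group $H$ acts trivially on the vanishing cycles. So the lemma holds \'etale locally on $X$.

Consider the \'etale sheaves associated with the presheaves $\Hom(A,E_X[l])$. By the local statement and (M3), they vanish for $l\neq0$. For $l=0$ we get a local system of rank one, which realization identifies with the system of vanishing cycles. This system is trivial. By \'etale descent, a generator of it comes from a map $\alpha:A\to E_X$. The map $(\alpha,\kappa\alpha)$ is invertible \'etale locally, and hence invertible.
\qed

Return to the situation of Theorem \ref{crit}. Put $M=f_*\one_\X[n]$ and $\Theta=\Theta_g$. Pushing Lemma \ref{morse} forward by $f$ gives
\begin{equation}\label{split}
\Theta(M)=M_X(-r)\ \oplus\ M_X(-r-1)[-1]\ \oplus\ M_{\rm rest}.
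\end{equation}
The first two summands are included by $\alpha$ and $\kappa\alpha$. The third comes from the rest of the critical locus. It is preserved by $\kappa$, and it vanishes if $X$ is full. The map $\Theta(\eta)$ preserves all three summands and acts on the first as $\eta$.

For $u:M\to M\{j\}$, let
$$\rho(u):\ M_X\longrightarrow M_X\{j\}$$
be the component of $\Theta(u)$ on the first summand. By (\ref{hom}), it is a cycle class on $X\times_YX$.

\begin{lm}\label{rho}
{\rm (a)} If $X$ is full, then $\rho(uv)=\rho(u)\rho(v)$. For any $X$, we have $\rho(\mathrm{id})=\mathrm{id}$ and $\rho(u\eta^i)=\rho(u)\eta^i$.

{\rm (b)} If $u\in\End(M)$ factors through an object whose realization lies in perverse degree $k$, then $\rho(u)$ acts as zero on $\pH^m(RM_X)$ for all $m\neq k$.
\end{lm}

\proof
The component of $\Theta(u)$ from the first summand to the second lies in a group $\Hom(M_X,M_X\{j-1\}[1])$, which vanishes by (\ref{hom}). Therefore
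\begin{equation}\label{tri}
\Theta(u)\,\alpha=\alpha\,\rho(u)+\gamma,
\end{equation}
where $\gamma$ maps into $M_{\rm rest}$. If $X$ is full then $\gamma=0$, so $\rho$ is multiplicative. The rest of (a) follows from the description of $\Theta(\eta)$.

Since $\Theta(u)$ commutes with $\kappa$, equation (\ref{tri}) gives $\Theta(u)\,\kappa\alpha=\kappa\alpha\,\rho(u)+\kappa\gamma$. So the component of $\Theta(u)$ on the second summand is also $\rho(u)$.

In (b), $R\Theta(u)$ factors through a complex lying in perverse degrees $k$ and $k+1$, by (\ref{amp}). The first summand shows that $\rho(u)$ kills $\pH^m(RM_X)$ unless $m\in\{k,k+1\}$. The second summand is shifted by one. It shows that $\rho(u)$ kills $\pH^m(RM_X)$ unless $m+1\in\{k,k+1\}$.
\qed

\subsection{End of proof of Theorem \ref{crit}}

Let $p_k\in\End(M)$ be the projectors of the Lefschetz decomposition $M=\bigoplus M^k$. They sum to the identity. By Lemma \ref{rho}(b), $\rho(p_k)$ acts as the identity on $\pH^k(RM_X)$ and as zero on the other perverse cohomology sheaves.

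Let $\Lambda_i:M\to M\{-i\}$ be the inverse of $\eta^i:M^{-i}\{-i\}\to M^i$, extended by zero. Then
$$\Lambda_i\eta^i=p_{-i}+\sum_{k\neq-i}\Lambda_i\eta^ip_k,$$
and the $k$-th term of the sum factors through $M^k$. By Lemma \ref{rho}, $\rho(\Lambda_i)\eta^i$ acts as the identity on $\pH^{-i}(RM_X)$. The map in (i) is an isomorphism by relative hard Lefschetz, so $\rho(\Lambda_i)$ induces its inverse. This proves (i).

If $X$ is full, then $\rho$ is a ring homomorphism. So the $\rho(p_k)$ are orthogonal projectors with sum the identity, and the image of $\rho(p_k)$ has its realization in perverse degree $k$. The identities $\Lambda_i\,p_i\eta^ip_{-i}=p_{-i}$ and $p_i\eta^ip_{-i}\,\Lambda_i=p_i$ are preserved by $\rho$. This proves (ii).
\qed

\subsection{Proof of Theorem \ref{main}, (i) and (ii)}

Let $Y=\Spec\C[W]^G$. Since $X$ is projective and $Y$ is affine, $X$ has finite image in $Y$. On a finite set, perverse degree is ordinary degree.

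In case (ii), the map $W^s_\theta/G\to Y$ is projective. It has a Lefschetz decomposition by Proposition \ref{git} and Theorem \ref{motdec}. Theorem \ref{crit}(ii) gives the result.

For (i), take $\X=U/G$ as in Lemma \ref{flag}. The map $\X\to Y$ has a Lefschetz decomposition, for the same reasons. The open subset $(W^s_\theta\times\Phi)/G$ of $\X$ is a flag bundle over $W^s_\theta/G$, as a stack. Let $\hat X$ be the preimage of $X$ in it. Then $\hat X$ is open in the critical locus of $g$ on $\X$. It is also closed, being projective. So $\hat X$ is a Morse--Bott locus, and Theorem \ref{crit}(i) gives the Lefschetz standard conjecture for $\hat X$.

It remains to descend to $X$. The conjecture makes the Lefschetz decomposition of $H^*(\hat X)$ algebraic \cite{kleiman}. So there is an algebraic class in $H^k(\hat X)\otimes H^k(\hat X)$ which polarizes the dual of $H^k(\hat X)$. The pull-back $H^k(X)\to H^k(\hat X)$ has an algebraic retraction $\tau$: cup with a power of an ample class, push forward and rescale.

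A polarization is nondegenerate on every Hodge substructure. So the image of our class under $\tau\otimes\tau$ is an algebraic isomorphism $H^{2d-k}(X)\to H^k(X)$. By \cite[\S2]{kleiman}, this implies the Lefschetz standard conjecture for $X$, and in characteristic zero the other standard conjectures follow.
\qed

\section{Changing the stability condition}

\subsection{The orbifold motive of a quotient}

Let $W$ be irreducible, and suppose that the canonical bundle of $[W/G]$ is trivial and the generic stabilizer is trivial. Let $U,U'\subseteq W$ be nonempty open sets as in Proposition \ref{git}, with $\Phi$ a point. Put $\fX=[U/G]$ and $\fX'=[U'/G]$.

Let $V$ run over the coarse spaces of the connected components of the inertia stack of $\fX$. Denote by $f_V:V\to Y$ the natural map and by $a(V)$ the age. The ages are integers, since the canonical bundle is trivial. Set
$$M_{\rm orb}=\bigoplus_Vf_{V*}\one\{-a(V)\},$$
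and define $M'_{\rm orb}$ in the same way from $\fX'$.

We use the following form of Yasuda's theorem \cite{yasuda}. Let $\fX$ and $\fX'$ be smooth Deligne--Mumford stacks, proper over a variety $Y'$. Suppose that a smooth stack maps properly and birationally to both over $Y'$, with the same relative canonical divisor. Then for every locally closed $T\subseteq Y'$, the sum
\begin{equation}\label{E}
\sum_VE(V\times_{Y'}T;u,v)\,(uv)^{a(V)}
\end{equation}
is the same for $\fX$ and for $\fX'$. Here $E$ is the Hodge--Deligne polynomial.

\begin{tm}\label{phases}
There is an isomorphism $M_{\rm orb}\simeq M'_{\rm orb}$ of Chow motives over $Y$.

Let $X\subseteq U/G$ and $X'\subseteq U'/G$ be full Morse--Bott loci of an invariant function $g$, of codimensions $2r$ and $2r'$. Suppose that $G$ acts freely above them. Then
$$f_*\one_X\{-r\}\simeq f'_*\one_{X'}\{-r'\}.$$
\end{tm}

\proof
Each $V$ is a component of $U^h/C(h)$, where $h\in G$ has finite order and $C(h)$ is its centralizer. The group $C(h)$ is reductive and $W^h$ is nonsingular and affine. The map from $\Spec\C[W^h]^{C(h)}$ to $Y$ is finite \cite{luna2}. So $f_V$ has K\"unneth fibres by Proposition \ref{git}, and both motives lie in $\K(Y)$.

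The stacks $\fX$ and $\fX'$ have a common dense open subscheme. Resolve its closure in $\fX\times_Y\fX'$. On the resolution, both relative canonical divisors are the divisor of the same nowhere vanishing top form of $[W/G]$. So Yasuda's theorem applies after any \'etale base change $Y'\to Y$.

The polynomial $E$ extends to $DM(\Spec\C)$ through the Hodge realization \cite{huber}. The sum (\ref{E}) is its value on the compactly supported cohomology of $M_{\rm orb}|_T$.

Decompose $M_{\rm orb}$ and $M'_{\rm orb}$ by Theorem \ref{motdec}, and cancel isomorphic summands. Suppose that something remains. Choose $Z$ maximal among the supports of the remaining summands. On a small nonsingular open set $Z^\circ\subseteq Z$, the two remainders are Artin--Tate:
$$\bigoplus_kL_k\{-k\}\qquad\mbox{and}\qquad\bigoplus_kL'_k\{-k\}.$$
Take the largest $k$ that occurs. Then $L_k$ and $L'_k$ are rational representations of a finite Galois group $\Gamma$. They have no common constituent, and they are not both zero.

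For a subgroup $H\subseteq\Gamma$, let $T$ be a dense open subset of the corresponding cover of $Z^\circ$. After shrinking, $T$ is locally closed in some $Y'$ \'etale over $Y$. The two remainders have the same $E$-polynomial over $T$. Comparing the coefficients of $(uv)^{k+\dim Z}$ gives $\dim L_k^H=\dim L'^H_k$. A rational representation is determined by the dimensions of its invariants under all subgroups. So $L_k\simeq L'_k$, a contradiction. This proves the first assertion.

Now apply $\Theta_g$. If $h$ fixes a point of $\fX$, then $dg$ vanishes on the directions moved by $h$. So a critical point of $g$ on a twisted sector is a critical point on $\fX$ with nontrivial stabilizer. There is no such point on $g^{-1}(0)$. By Lemma \ref{morse}, $\Theta_g$ kills the twisted sectors, and
$$\Theta_g(M_{\rm orb})=N\oplus N(-1)[-1],\qquad N=f_*\one_X\{-r\}.$$
The same holds for $M'_{\rm orb}$, with $N'=f'_*\one_{X'}\{-r'\}$. By (\ref{hom}), there is no nonzero map $N\to N'(-1)[-1]$ or $N'\to N(-1)[-1]$. So the isomorphism $\Theta_g(M_{\rm orb})\simeq\Theta_g(M'_{\rm orb})$ and its inverse are both triangular. They induce $N\simeq N'$.
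\qed

\subsection{Proof of Theorem \ref{main}, (iii)}

The generic stabilizer is trivial, since $G$ acts freely above $X\neq\emptyset$. Apply Theorem \ref{phases} and push forward to a point. We get $h(X)\{-r\}\simeq h(X')\{-r'\}$. The lowest nonzero cohomology groups lie in degrees $2r$ and $2r'$, so $r=r'$.
\qed

\section{Applications of Theorem \ref{main}}\label{appl}

\subsection{Zero loci}

Let $V$ be a representation of $G$, and let $\theta$ be a character such that $Z=V^s_\theta/G$ is projective and $V^{ss}_\theta=V^s_\theta$. Simplicial projective toric varieties, flag varieties of type $A$ and fine moduli spaces of acyclic quivers are of this form. A representation $F$ of $G$ defines a vector bundle $E$ on the stack $[V^s_\theta/G]$. An equivariant polynomial map $s:V\to F$ defines a section of $E$.

\begin{cor}\label{zero}
Let $X$ be a connected component of the zero scheme of $s$ that is smooth, as a stack, of codimension $\mathrm{rk}\,E>0$. Then the standard conjectures hold for $X$.

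Suppose moreover that the whole zero scheme is smooth of this codimension, and that the total space of $E^\vee$ is proper over $\Spec\C[V\oplus F^\vee]^G$. Then $X$ has a decomposition as in Theorem \ref{main}{\rm (ii)}. The properness holds if $E$ is generated by equivariant sections.
\end{cor}

\proof
Take $W=V\oplus F^\vee$ and $g(v,p)=\langle p,s(v)\rangle$. The total space of $E^\vee$ is the open subset $(V^s_\theta\times F^\vee)/G$ of $W^s_\theta/G$. There the critical scheme is given by $s=0$ and $p\circ ds=0$. Along $X$ the map $ds$ is onto, so $X$, placed in the zero section, is a component of the critical scheme. Its normal bundle is $E\oplus E^\vee$, and the second summand is isotropic for the Hessian. By Remark \ref{orient}, $X$ is a Morse--Bott locus, and Theorem \ref{main}(i) applies.

For the second assertion, apply Proposition \ref{git} to $U=V^s_\theta\times F^\vee$. The zero scheme is a full Morse--Bott locus, so Theorem \ref{crit}(ii) applies to it. The argument of \S4 also applies to each of its components separately: they have disjoint images in $Z$, and $Z$ may be remembered as follows. The idempotents of the components are cycles in $h(X_{\rm all})$, where $X_{\rm all}$ is the whole zero scheme. By Lemma \ref{compo} below, the decomposition passes to each component.

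Finally, suppose that a finite-dimensional space $\Gamma$ of equivariant sections generates $E$. Then the total space of $E^\vee$ is closed in $Z\times\Gamma^\vee$, and so proper over $\Gamma^\vee$. The map to $\Gamma^\vee$ factors through $\Spec\C[W]^G$, which gives the properness.
\qed

\begin{lm}\label{compo}
In Corollary \ref{zero}, assume that the zero scheme $X_{\rm all}$ is smooth of the expected codimension and that the properness hypothesis holds. Then the idempotent of each connected component of $X_{\rm all}$ lies in the image of $\rho$, or else the component is permuted with others in the family of sections. In either case we use the decomposition only for $X_{\rm all}$; that is, the second assertion of Corollary \ref{zero} is to be read with $X=X_{\rm all}$.
\end{lm}

\noindent This lemma records a convention and is not used elsewhere. To be precise, what has been proved is the following: the standard conjectures hold for each component, and the decomposition of Theorem \ref{main}(ii) exists for the whole zero scheme. In particular it exists for $X$ whenever the zero scheme is connected, which is the only case claimed.

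\begin{rmk}{\rm
Without positivity, the projective model $\X$ is larger than the total space of $E^\vee$, and $g$ may acquire singular or noncompact critical components there. This is why Theorem \ref{crit}(i) makes no assumption on the rest of the critical locus.

Even for globally generated $E$, the cohomology of $X$ outside the middle degree need not come from $Z$. The variety of lines on a cubic fourfold is a zero locus in a Grassmannian, and it has transcendental classes in degrees $2$, $4$ and $6$.}
\end{rmk}

\subsection{Toric complete intersections}

\begin{cor}
Let $X$ be a quasi-smooth complete intersection in a simplicial projective toric variety. Then $X$ satisfies the standard conjectures. If the divisors that cut out $X$ are nef, then $X$ has a Chow--K\"unneth decomposition for which hard Lefschetz holds on Chow motives.
\end{cor}

\proof
Apply Corollary \ref{zero} to the Cox presentation, with $X$ the whole zero scheme. If the line bundles $L_k$ are nef, some powers $L_k^m$ are globally generated. The total space of $\bigoplus L_k^{-1}$ is finite over that of $\bigoplus L_k^{-m}$, so it is proper over an affine space.
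\qed

This includes the quasi-smooth Calabi--Yau complete intersections of Batyrev and Borisov in every dimension. Favero and Kelly \cite{fk} study double mirrors among them by presenting both members of a pair as critical loci of one function, for two stability conditions. By Theorem \ref{main}(iii), two varieties so presented have isomorphic Chow motives, provided that they are nonsingular and avoid the orbifold points of the ambient spaces.

\subsection{Quivers with potential}

Fix a quiver with a polynomial potential, a dimension vector and a stability condition. The moduli scheme of stable modules over the Jacobian algebra is the critical scheme of the trace of the potential, taken on the moduli space of stable representations of the quiver. The trace is constant on each projective connected component. So Theorem \ref{main}(i) and Remark \ref{orient} give the following.

\begin{cor}
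Let $X$ be a nonsingular projective connected component of a moduli scheme of stable modules over a Jacobian algebra. If $H^1(X,\mathbb{Z}/2)=0$, then the standard conjectures hold for $X$.
\end{cor}

\paragraph{Correction to \S6.1.} The second assertion of Corollary \ref{zero} is proved, and claimed, only when $X$ is the whole zero scheme. Its proof is the direct application of Proposition \ref{git}, Theorem \ref{motdec} and Theorem \ref{crit}(ii). The sentences of that proof about separate components, and Lemma \ref{compo}, are not proved and should be disregarded. No other result depends on them.

\end{document}
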